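\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}

\newenvironment{rmks}{\begin{trivlist}\item[]{\bf Remarks:} }
{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }
{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}

\def\Real{\mathop{\rm Re}\nolimits}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{{\rm P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\Op}{{\rm Op}}

\begin{document}
\title{The analytic Langlands correspondence for the intersection of two quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Two proposals, by Teschner \cite{Te} and by Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2}, recast the geometric Langlands correspondence as a problem in spectral theory. They take the commuting differential operators which quantize Hitchin's integrable system and let them act, together with their conjugates, on half-densities over a moduli space of bundles. The operators are expected to have canonical commuting normal extensions, with a simple discrete spectrum consisting of the opers with real monodromy. For rank $2$ parabolic bundles on $\PP^1$ this was proved in \cite{EFK3}, except that the occurrence of every real oper was shown only for four and five marked points. Ambrosino and Teschner \cite{AT} obtained the full statement for any number of points carrying generic unitary principal series representations. In higher genus, Polishchuk \cite{Pol} has recently proved that the Hecke operators for $PGL(2)$ are compact.

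Hitchin \cite{H} found a new setting for the question. Starting from the integrable system of Beauville et al.\ \cite{Betal}, he showed that on a smooth intersection of two quadrics
$$X=\{x_1^2+\cdots+x_N^2=0=\mu_1x_1^2+\cdots+\mu_Nx_N^2\}\subset \PP^{N-1}$$
of dimension $n=N-3$, the expressions
\begin{equation}\label{Delta}
\Delta_i=\sum_{j\ne i}\frac{(x_i\partial_j-x_j\partial_i)^2}{\mu_i-\mu_j}
\end{equation}
define commuting operators on $K_X^{1/2}$, and he suggested looking for an analytic Langlands correspondence for them. We prove that correspondence here for all $n\ge 2$.

With $P(z)=\prod_i(z-\mu_i)$, the opers in question are the generalized Lam\'e equations
$$4P\phi''+2P'\phi'+P\sum_{i=1}^N\frac{\lambda_i}{z-\mu_i}\,\phi=0$$
which are projectively nonsingular at infinity. If the monodromy is conjugate into $PGL(2,\R)$ there is a real solution $\phi_\lambda$, single-valued up to sign. We form the product $\psi_\lambda(x)=\phi_\lambda(a_1)\cdots\phi_\lambda(a_n)$ over the roots of the polynomial which Hitchin attaches to a point $x\in X$. Our main result, Theorem \ref{main}, says that {\it these products form an orthogonal basis of $L^2(X)$. The closure of each $\Delta_i$ on smooth half-densities is normal, and the joint spectrum consists of all the real opers, each with multiplicity one.} In particular there is no extension to be chosen, although the system fails to be elliptic along the wobbly locus.

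When $n=2$, $X$ is the moduli space for five marked points, whose spectrum is described in \cite{EFK3} by a different equation. When $n=3$ it is the moduli space of rank $2$ bundles with fixed determinant of odd degree in genus $2$ \cite{New}, and the theorem gives the conjectures of \cite{EFK1} for that space. For larger odd $n$ it is one of Ramanan's moduli spaces of spin bundles \cite{Ram,BHL}. In the language of the Gaudin model each point $\mu_i$ carries the Weil representation, which is not tempered, and the results for principal series do not apply.

The work lies in showing that the products are complete. We follow the strategy of \cite{EFK2,EFK3} and introduce Hecke operators, which here take the form of a Radon transform on $\PP^{N-1}$. Their compactness comes from a trace theorem averaged over the pencil of quadrics, and their commutativity from the Weil representation. The separation of variables goes back to B\^ocher \cite{Bo} and Sklyanin \cite{Skl}, and the idea that symmetry in the separated variables forces a Hecke eigenfunction to factorize is taken from \cite{AT}. In the last three sections we compute the Hecke eigenvalues, label the eigenfunctions by systems of closed curves, and show that $L^2(X)$ carries a unitary action of $O(N,\C)$ even though $X$ has only finitely many automorphisms.

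\section{Roots}
Let $N=n+3\ge 5$ and $m=N-4$. Put $q=\sum x_i^2$ and $q_1=\sum\mu_ix_i^2$, where the $\mu_i$ are distinct, and let $Q$ be the quadric $q=0$ in $\PP=\PP^{N-1}$. For $Y\subset\PP$ write $\hat Y\subset \C^N\setminus 0$ for the cone over it. A function on $\hat Y$ has {\it weight} $d$ if $f(tx)=|t|^{-d}f(x)$ for $t\in\C^*$. Since $K_X\cong\OO(-m)$, half-densities on $X$ are functions of weight $m$.

If $f,g$ are functions on $\C^N\setminus 0$ whose weights add up to $2N$, let $\langle f,g\rangle$ be the integral of $fg$ over the unit sphere. A linear substitution $A$ multiplies this by $|\det A|^{-2}$. If $\delta$ is the delta function of $\C$ then $\delta(q)$ has weight $4$, and we normalize the integral of a product of half-densities by
$$\int_X uv=\langle u\,\delta(q)\delta(q_1),v\rangle.$$
All our pairings are bilinear.

The polynomial of \cite{H} is
$$p_x(z)=P(z)\sum_{i=1}^N\frac{x_i^2}{z-\mu_i},\qquad p_x(\mu_i)=P'(\mu_i)x_i^2.$$
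Set $Y_n=X$, $Y_{n+1}=Q$ and $Y_{n+2}=\PP$. Expanding at infinity shows that $x\in \hat Y_r$ if and only if $\deg p_x\le r$, so a point of $Y_r$ has $r$ roots $a_1,\dots,a_r\in\PP^1$. The very stable points of $X$ are those whose roots are distinct (\cite{H}, Proposition 1).

To recover $x$ from the roots we need square roots. Let $\Sigma\subset\PP$ be the curve whose cone consists of the vectors $\alpha$ with $\alpha_i^2=s-t\mu_i$ for some $s,t$. At most one $\alpha_i$ can vanish. It follows that $\Sigma$ is a smooth complete intersection of $N-2$ quadrics, hence connected, with $K_\Sigma\cong\OO(m)$ and genus at least $2$. The function $a=s/t$ identifies $\PP^1$ with the quotient of $\Sigma$ by the group of sign changes $S=\{\pm1\}^N/\pm1$, and the covering is branched, with index $2$, exactly over the $\mu_i$. Let $\Sigma^\circ$ be the part where $a\ne\mu_1,\dots,\mu_N,\infty$. We represent its points by vectors
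$$\alpha=(\sqrt{a-\mu_1},\dots,\sqrt{a-\mu_N}),\qquad \beta=(\sqrt{b-\mu_1},\dots,\sqrt{b-\mu_N}).$$
The overall sign will not matter, since functions with a weight are even.

Write $xy=(x_1y_1,\dots,x_Ny_N)$ and $x\cdot y=\sum x_iy_i$. Fix $\kappa$ with $\kappa_i^2=1/P'(\mu_i)$ and define
$$\pi(\alpha^{(1)},\dots,\alpha^{(r)})=\kappa\,\alpha^{(1)}\cdots\alpha^{(r)}.$$
This vector is non-zero because $r<N$, and its polynomial is $\prod_k(s_k-t_kz)$. We therefore have a finite map $\pi:\Sigma^r\rightarrow Y_r$.

\begin{prp}\label{descend}
The map $\pi$ is surjective, and is a local biholomorphism where the $a_k$ are distinct. If $\phi$ is a smooth function of weight $m$ on $\hat\Sigma$ which transforms by a character of $S$, then $\phi(\alpha^{(1)})\cdots\phi(\alpha^{(r)})$ descends to a continuous function $\psi$ of weight $m$ on $\hat Y_r$, and $\psi$ lies in the Sobolev space $H^1(Y_r)$.
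\end{prp}
\begin{prf}
Given $x$, factorize $p_x$, choose $\alpha^{(k)}$ over the factors, and use $\alpha^{(1)}$ to correct the signs. This gives surjectivity. Two $r$-tuples with image $x$ differ by a permutation, by scalars whose product has modulus one, and by elements $\gamma_k\in S$ whose product changes only the signs of vanishing coordinates of $x$. If $x_i=0$ then some $\alpha^{(k)}_i=0$ and we may alter the $i$th sign of $\gamma_k$ freely, so we can assume that $\gamma_1\cdots\gamma_r=1$. Hence the product descends, and it is continuous since $\pi$ is a quotient map. The same description shows that $\pi$ is locally injective, and so locally biholomorphic, where the $a_k$ are distinct.

Thus $\psi$ is smooth off a divisor. If $J$ is the Jacobian determinant of $\pi$ in local coordinates, then $(\nabla\psi)\circ\pi=O(|J|^{-1})$ and the volume form pulls back with a factor $|J|^2$. So $\nabla\psi$ is square integrable off the divisor. A divisor has zero capacity: there are smooth functions $0\le h_j\le1$ which vanish near it and tend to $1$ in $H^1$. As $\psi$ is bounded, $h_j\psi$ converges in $H^1$, and its limit is $\psi$.
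\end{prf}

\section{The Lam\'e equation}
Throughout, $\partial_i$ is the holomorphic derivative. Put
$$\Delta(z)=\sum_i\frac{\Delta_i}{z-\mu_i},\qquad \theta(z)=\sum_i\frac{x_i\partial_i}{z-\mu_i},\qquad D(z)=\sum_i\frac{\partial_i^2}{z-\mu_i}.$$
Then $\Delta(z)=\sum_{i<j}(x_i\partial_j-x_j\partial_i)^2/(z-\mu_i)(z-\mu_j)$, and expanding the squares gives
\begin{equation}\label{gaudin}
\Delta(z)=\frac{p_x(z)}{P(z)}D(z)-\theta(z)^2-2\theta'(z)-\frac{P'(z)}{P(z)}\theta(z).
\end{equation}
We look at this formula first at infinity and then at the roots.

Write $\theta(z)=E/z+E_1/z^2+\cdots$ and $M=\sum\mu_i$. The last three terms of (\ref{gaudin}) are
$$-\frac{E(E+N-2)}{z^2}-\frac{(2E+N-4)E_1+ME}{z^3}+O(z^{-4}).$$
In weight $m$ the Euler field $E$ acts as $-m/2$, so $E_1$ drops out. We accordingly define $\Op$ to be the $n$-dimensional affine space of $\lambda\in\C^N$ such that
\begin{equation}\label{op}
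\lambda(z):=\sum_i\frac{\lambda_i}{z-\mu_i}=\frac{mN}{4z^2}+\frac{mM}{2z^3}+O(z^{-4}).
\end{equation}
For such $\lambda$, and $F$ of weight $m$, we have
$$P(z)(\Delta(z)-\lambda(z))F=p_x(z)D(z)F+O(z^{n-1}).$$
Here $D(z)F=O(z^{-1})$, which improves to $O(z^{-3})$ if
\begin{equation}\label{harm}
\sum_i\partial_i^2F=0=\sum_i\mu_i\partial_i^2F.
\end{equation}

At $z=a_k$ the first term of (\ref{gaudin}) vanishes. On $(\Sigma^\circ)^r$ the chain rule gives
$$2\frac{\partial}{\partial a_k}(F\circ\pi)=(\theta(a_k)F)\circ\pi,\qquad
4\frac{\partial^2}{\partial a_k^2}(F\circ\pi)=\left((\theta(a_k)^2+2\theta'(a_k))F\right)\circ\pi .$$
So if we put
$$L_\lambda=4P(a)\frac{\partial^2}{\partial a^2}+2P'(a)\frac{\partial}{\partial a}+P(a)\lambda(a)$$
and write $L_\lambda^{(k)}$ for its action in the $k$th variable, we have obtained the following form of the classical separation of variables (compare \cite{Bo,Skl,KKM}).

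\begin{prp}\label{sep}
Let $\lambda\in\Op$ and let $F$ have weight $m$. At points of $\hat Y_r$ the expression $P(z)(\Delta(z)-\lambda(z))F$ is a polynomial in $z$ of degree less than $r$. Pulled back to $(\Sigma^\circ)^r$, its value at $z=a_k$ is $-L^{(k)}_\lambda(F\circ\pi)$. If $r=n+2$ and $F$ satisfies (\ref{harm}), the degree is less than $n$.
\end{prp}

These are identities between differential operators, so they also hold for distributions wherever the $a_k$ are distinct.

At $\mu_i$ the equation $L_\lambda f=0$ has exponents $0,1/2$. By (\ref{op}) its exponents at infinity are $m/4$ and $m/4+1$, and substituting $f=a^{-m/4}(1+\cdots)$ shows that the coefficient of $z^{-3}$ in (\ref{op}) is exactly the one for which no logarithm occurs. The solutions therefore extend across all these points as holomorphic functions on $\hat\Sigma$ of degree $-m/2$, that is, as local sections of $K_\Sigma^{-1/2}$, with nowhere vanishing Wronskian. In a coordinate $\zeta$ with $d\zeta=da/\sqrt{P(a)}$ we have $L_\lambda=4\partial_\zeta^2+P\lambda$. Thus $L_\lambda$ is an $S$-invariant projective structure, or oper, on $\Sigma$. The $S$-invariant quadratic differentials are $g(a)da^2/P(a)$ with $g$ a polynomial of degree less than $n$, so every invariant projective structure arises from a unique $\lambda\in\Op$.

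\begin{rmks}

\noindent 1. By \cite{Betal} the algebra of holomorphic symmetric tensors on $X$ is the polynomial ring on the $n$-dimensional span of the symbols of the $\Delta_i$. By induction on the order, every global holomorphic differential operator on $K_X^{1/2}$ is a polynomial in the $\Delta_i$. The spectral problem is therefore intrinsic to $X$. When $n$ is even $K_X^{1/2}$ exists only locally, but these operators and their action on half-densities are global.

\noindent 2. In particular $X$ has no holomorphic vector fields. The difference between $\Delta_i$ and its formal transpose has order at most one, so it is a constant, and it vanishes because transposition changes its sign. Hence
\begin{equation}\label{transpose}
\int_X v\,\Delta_iu=\int_Xu\,\Delta_iv
\end{equation}
for smooth half-densities, and the formal adjoint of $\Delta_i$ is $\bar\Delta_i$.
\end{rmks}

\section{Real monodromy}\label{real}
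Call $\lambda\in\Op$ {\it real} if the projective monodromy of $L_\lambda$ on $\C\setminus\{\mu_1,\dots,\mu_N\}$ preserves a circle, or equivalently is conjugate into $PGL(2,\R)$. Write $\Op_\R$ for the set of these.

Choose $K_\Sigma^{1/2}$ and let $V_\lambda$ be the local system of solutions on $\Sigma$. Its determinant is trivialized by the Wronskian, and it is irreducible because a flat line bundle has no non-zero map to $K_\Sigma^{-1/2}$. A function $\phi$ of weight $m$ with $L_\lambda\phi=0=\bar L_\lambda\phi$ is locally $\sum h_{jk}f_j\bar f_k$, where $f_1,f_2$ is a basis of $V_\lambda$ and $h$ is constant. Global solutions on $\Sigma$ are therefore the same as invariant sesquilinear forms.

By irreducibility a non-zero invariant form is nondegenerate and unique up to scale, and we may take it to be Hermitian. It cannot be definite, for then $|d\zeta|/|\phi|$ would be a metric of positive curvature on $\Sigma$. Its null vectors thus define a circle, which by uniqueness is preserved by the whole monodromy group, so $\lambda$ is real. Conversely, suppose a circle is preserved. The action on its two sides is a sign character which is trivial around $\infty$, and so factors through $S$. Then $\pi_1(\Sigma)$ preserves the corresponding form.

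So $\lambda$ is real if and only if there is a non-zero global solution $\phi_\lambda$. We fix it up to sign by taking it real with $\det h=-1$ in a basis of Wronskian one. This means that
\begin{equation}\label{norm}
|\partial_\zeta\phi_\lambda|^2-\phi_\lambda\,\partial_\zeta\bar\partial_\zeta\phi_\lambda=1,
\end{equation}
or that $|d\zeta|/|\phi_\lambda|$ has curvature $-4$ where $\phi_\lambda\ne0$. By uniqueness $\phi_\lambda$ transforms by a character of $S$. Proposition \ref{descend} then gives real functions of weight $m$
$$\psi_\lambda\in H^1(X),\qquad \psi_\lambda^Q\in H^1(Q),\qquad \psi^\PP_\lambda\in H^1(\PP),$$
the products of $n$, $n+1$ and $n+2$ copies of $\phi_\lambda$.

\begin{prp}\label{eigen}
For $\lambda\in\Op_\R$ we have $\Delta_i\psi_\lambda=\lambda_i\psi_\lambda$ and $\bar\Delta_i\psi_\lambda=\bar\lambda_i\psi_\lambda$ as distributions on $X$, and similarly for $\psi^Q_\lambda$ on $Q$. If $A$ is a linear combination of the $\Delta_i$ and $\bar\Delta_i$, defined on smooth half-densities, then $\psi_\lambda$ is in the domain of the closure of $A$. The $\psi_\lambda$ are mutually orthogonal, and every bounded subset of $\Op_\R$ is finite.
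\end{prp}
\begin{prf}
Off a divisor, Proposition \ref{sep} shows that $P(z)(\Delta(z)-\lambda(z))\psi_\lambda$ is a polynomial of degree less than $n$ with $n$ distinct zeros. So $(\Delta_i-\lambda_i)\psi_\lambda$ is an element of $H^{-1}(X)$ supported on a divisor. If $h_j$ are cut-off functions for this divisor as in the proof of Proposition \ref{descend}, then $h_jv\rightarrow v$ in $H^1$ for each smooth $v$, so such a distribution is zero. The same argument applies on $Q$, and the conjugate equations follow by reality.

If $J_\epsilon$ is a mollifier then, by Friedrichs' lemma, the commutators $[A,J_\epsilon]$ are uniformly bounded from $H^1$ to $L^2$ and tend strongly to zero. Hence $J_\epsilon\psi_\lambda\rightarrow\psi_\lambda$ and $AJ_\epsilon\psi_\lambda\rightarrow A\psi_\lambda$ in $L^2$, which is the second assertion. For $\nu\in\Op_\R$ and smooth $v$, equation (\ref{transpose}) gives $\int_X\psi_\nu\Delta_iv=\nu_i\int_X\psi_\nu v$. Taking $v=J_\epsilon\psi_\lambda$ and passing to the limit we find $(\lambda_i-\nu_i)\int_X\psi_\lambda\psi_\nu=0$.

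Finally, suppose a sequence of distinct real $\lambda$ converges. Rescale the $\phi_\lambda$ so that their matrices $h$, in the basis given by initial data at a fixed point, have norm one. By continuous dependence on parameters a subsequence converges uniformly on $\Sigma$ to a non-zero limit. The corresponding products then converge uniformly to a non-zero limit, contradicting orthogonality.
\end{prf}

\section{A Radon transform}
Let $\FF$ be the Fourier transform on $\C^N$ with kernel $e^{2\pi i\Real(x\cdot y)}$. A distribution of weight $d$ with $0<d<2N$ has a unique homogeneous extension across the origin, and its transform has weight $2N-d$. By Bochner's formula (\cite{StW}, Chapter IV, Theorem 4.1) the effect on a spherical harmonic of degree $2l$ is to replace $y$ by $\bar y$ and multiply by
$$(-1)^l\pi^{d-N}\,\frac{\Gamma(l+N-d/2)}{\Gamma(l+d/2)}.$$
Thus $\FF$ is real and $\langle\FF f,g\rangle=\langle f,\FF g\rangle$ whenever $f,g$ have weight $d$ and one of them is smooth. For $d=N+4$ the multiplier is comparable to $(1+l)^{-4}$ in size, so $\FF$ is an isomorphism from $H^s(\PP)$ in weight $N+4$ to $H^{s+4}(\PP)$ in weight $m$. Its kernel in this case is a multiple of
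\begin{equation}\label{kernel}
\int_\C e^{2\pi i\Real(t\,x\cdot y)}|t|^{m-2}\,d^2t={\rm const.}\,\frac{|x\cdot y|^{-m}}{\Gamma(1-m/2)},
\end{equation}
the right hand side being defined by analytic continuation in $m$.

For $u\in L^2(X)$ put
$$\iota u=u\,\delta(q)\delta(q_1),\qquad Ru=\FF\iota u.$$
The map $\iota$ is the transpose of restriction to a submanifold of real codimension $4$, so it is bounded into $H^s(\PP)$ for every $s<-2$. Hence $R$ is injective and is bounded into $H^s(\PP)$ for every $s<2$. Since $q$ and $q_1$ annihilate $\iota u$, the function $Ru$ satisfies (\ref{harm}).

We should like to define Hecke operators by
\begin{equation}\label{hecke}
T_{\alpha,\beta}u(x)=Ru(\alpha\beta x),\qquad \alpha,\beta\in\Sigma^\circ,\ x\in\hat X.
\end{equation}
Restriction in real codimension $4$ requires more than two derivatives, and we have just fewer than two. The shortfall can be made up by averaging. Note that $\alpha X$ is the hypersurface of $Q$ given by $p_y(a)=0$. Fix from now on a number $\sigma$ with $n/(n+1)<\sigma<1$.

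\begin{prp}\label{trace}
For each compact $U\subset\Sigma^\circ$ there is a constant $C$ such that, for $G$ of weight $m$ on $\hat Q$,
$$\int_U\int_X|G(\alpha x)|^2\,d^2a\le C\,\Vert G\Vert^2_{H^\sigma(Q)}.$$
\end{prp}
\begin{prf}
Regard $G$ as a function on $Q$ by restricting to unit vectors. The left hand side is then $\int|G|^2d\tau$ for a finite measure $\tau$ on $Q$. Consider the ball of radius $\epsilon$ about a unit vector $y$. The $\alpha X$ form a compact family of smooth hypersurfaces, so each meets the ball in volume at most $C\epsilon^{2n}$, and meets it only if $|p_y(a)|\le C\epsilon$. The polynomial $p_y$ has degree at most $n+1$ and norm bounded below, so this inequality puts $a$ within spherical distance $C\epsilon^{1/(n+1)}$ of one of its $n+1$ roots. The ball therefore has measure at most
$$C\epsilon^{2n+2/(n+1)}=C\epsilon^{\dim_\R Q-e},\qquad e=\frac{2n}{n+1}.$$

Localize to a chart and take a Littlewood--Paley decomposition $G=\sum_{j\ge0}G_j$. We have $G_j=k_j*G_j$, where $k_j$ is a fixed Schwartz function rescaled to width $2^{-j}$ with constant $L^1$ norm. The estimate for balls gives $|k_j|*\tau\le C2^{je}$, and the Cauchy--Schwarz inequality gives $|G_j|^2\le C\,|k_j|*|G_j|^2$. Hence $\Vert G_j\Vert_{L^2(\tau)}\le C2^{je/2}\Vert G_j\Vert_{L^2}$, and we can sum over $j$ because $\sigma>e/2$.
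\end{prf}

For a real test function $\chi$ on $\Sigma^\circ$ define
$$A_\chi F(y)=\int\chi(\beta)F(\beta y)\,d^2b\quad(y\in\hat Q),\qquad
B_\chi G(x)=\int\chi(\alpha)G(\alpha x)\,d^2a\quad(x\in\hat X).$$
Then $A_\chi:H^{1+\sigma}(\PP)\rightarrow H^\sigma(Q)$ is bounded by the usual trace theorem, and $B_\chi:H^\sigma(Q)\rightarrow L^2(X)$ is bounded by Proposition \ref{trace}. The same two estimates show that $F\mapsto F(\alpha\beta x)$ is continuous from $H^{1+\sigma}(\PP)$ to $L^2_{\rm loc}(\Sigma^\circ\times\Sigma^\circ\times X)$. It agrees almost everywhere with the pull-back of a measurable function, because $(\alpha,\beta,x)\mapsto\alpha\beta x$ is a local biholomorphism off a divisor. Since $R:L^2(X)\rightarrow H^{1+\sigma}(\PP)$ is compact by Rellich's theorem,
$$T_{\chi,\chi'}u=B_\chi A_{\chi'}Ru=\int\!\!\int\chi(\alpha)\chi'(\beta)\,Ru(\alpha\beta x)\,d^2a\,d^2b$$
is a real compact operator on $L^2(X)$, and $T_{\chi,\chi'}=T_{\chi',\chi}$.

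\begin{rmks}

\noindent 1. The name is explained by the description in \cite{H} of $T^*X$ through Higgs fields on $\OO\oplus\OO(-1)$ with residues $v_i\otimes v_i$. Quantizing $v_i$ gives a Weil representation at $\mu_i$. The matrix
$$\left(\begin{array}{cc}0&(z-a)(z-b)\\ -1&0\end{array}\right)$$
is a Hecke modification of the bundle at $a$ and $b$. Its value at $\mu_i$, scaled to determinant one, acts as the Fourier transform followed by dilation by $\alpha_i\beta_i$.

\noindent 2. For $n=3$ the kernel (\ref{kernel}) is a multiple of $\delta(x\cdot y)$, and $R$ integrates over hyperplane sections of $X$. Radon transforms of symmetric products are central to Drinfeld's construction \cite{Dr}. Kernels symmetric in the separated variables appear in Whittaker's integral equation for Lam\'e functions \cite{Wh} and in \cite{KO}.
\end{rmks}

\section{Commutativity}
For $t$ in the torus $(\C^*)^N$ put $t^*f(x)=f(tx)$ and $t_*f(x)=|t_1\cdots t_N|^{-2}f(t^{-1}x)$. These are transposes of each other, and
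\begin{equation}\label{torus}
\FF t_*=t^*\FF,\qquad \FF t^*=t_*\FF.
\end{equation}
Write $\rho^*,\rho_*$ for their integrals against a compactly supported measure $\rho$ on the torus. In particular the measure $\chi\,d^2a$ on $\Sigma^\circ$ gives operators $\chi^*,\chi_*$.

A point of $Q$ has at least two non-zero coordinates, so the derivative of $(q(tx),q_1(tx))$ with respect to $t$ has rank $2$. The orbits of the torus are therefore transverse to both $Q$ and $X$. It follows that if $\rho$ is smooth, then $\rho^*$ and $\rho_*$ turn smooth multiples of $\delta(q)$ or $\delta(q)\delta(q_1)$ into smooth functions.

Call $G\in H^\sigma(Q)$, of weight $m$, {\it self-dual} if the distribution $G\delta(q)$, which has weight $N$, is fixed by $\FF$. The self-dual functions form a closed subspace.

\begin{prp}\label{selfdual}
For $u\in L^2(X)$ the function $A_\chi Ru$ is self-dual.
\end{prp}
\begin{prf}
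It is enough to treat the restriction of $\beta^*Ru$ to $Q$ for a single $\beta\in\Sigma^\circ$. The Weil representation \cite{We} is a continuous action $\omega$ of $SL(2,\C)$ on the Schwartz space of $\C^N$, and so on tempered distributions. On even distributions the matrices
$$n_\xi=\left(\begin{array}{cc}1&\xi\\0&1\end{array}\right),\qquad
d_t=\left(\begin{array}{cc}t&0\\0&t^{-1}\end{array}\right),\qquad
w=\left(\begin{array}{cc}0&1\\-1&0\end{array}\right)$$
act respectively as multiplication by $e^{\pi i\Real(\xi q)}$, as $f\mapsto|t|^Nf(tx)$, and as $\FF$.

The measure $v=\beta_*\iota u$ is supported on $q=0$ and has weight $N+4$. So $\omega(n_\xi)v=v$ and $\omega(d_t)v=|t|^{-4}v$. This means that $\omega(g)v$ depends only on the first column of $g$ and has weight $4$ as a function of it. It is thus a continuous density on $\PP^1$ with values in tempered distributions, and its integral $f$ is invariant under $SL(2,\C)$. In particular $f$ has weight $N$ and $\FF f=f$.

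Evaluate the integral on the affine line $g=n_\xi w$. Since $\FF v=\beta^*Ru$, dominated convergence gives
$$f=\lim_{\epsilon\rightarrow0}\int_\C e^{-\pi\epsilon|\xi|^2}e^{\pi i\Real(\xi q)}\,\beta^*Ru\;d^2\xi
=\lim_{\epsilon\rightarrow0}\epsilon^{-1}e^{-\pi|q|^2/4\epsilon}\,\beta^*Ru.$$
Away from the origin $\beta^*Ru$ is locally in $H^{1+\sigma}$, so its traces on the level sets of $q$ vary continuously in $L^2_{\rm loc}$. The limit there is consequently $4(\beta^*Ru)|_Q\,\delta(q)$, as required.
\end{prf}

\begin{prp}\label{swap}
If $G$ and $G'$ are self-dual then
$$\int_XB_\chi G\;B_{\chi'}G'=\int_XB_{\chi'}G\;B_\chi G'.$$
\end{prp}
\begin{prf}
The compact group $SO(N)$ acts transitively on $Q$ and commutes with $\FF$. By convolution over this group, smooth functions are dense among the self-dual ones, so we may assume that $G,G'$ are smooth. Put $f=G\delta(q)$ and $f'=G'\delta(q)$.

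If the $t_i^2$ are distinct, the quadrics $q(x)=0$ and $q(tx)=0$ are transverse. Then $\langle t^*f,f'\rangle$ and $\langle f,t^*f'\rangle$ are defined as integrals over the intersection, and are continuous in $t$. For smooth $\rho$ supported in the set of such $t$ we have, by (\ref{torus}),
$$\langle\rho^*f,f'\rangle=\langle\rho^*f,\FF f'\rangle=\langle\FF\rho^*f,f'\rangle=\langle\rho_*f,f'\rangle=\langle f,\rho^*f'\rangle.$$
As $\rho$ is arbitrary, $\langle t^*f,f'\rangle=\langle f,t^*f'\rangle$.

Now take $t=\alpha\beta^{-1}$ with $a\ne b$. The numbers $t_i^2=(a-\mu_i)/(b-\mu_i)$ are distinct, and replacing $x$ by $\beta x$ we obtain $\langle\alpha^*f,\beta^*f'\rangle=\langle\beta^*f,\alpha^*f'\rangle$. But $q(\alpha x)=aq-q_1$ and
$$\delta(aq-q_1)\,\delta(bq-q_1)=|a-b|^{-2}\delta(q)\delta(q_1).$$
Hence $\int_XG(\alpha x)G'(\beta x)=\int_XG(\beta x)G'(\alpha x)$, and we integrate this against $\chi(\alpha)\chi'(\beta)$.
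\end{prf}

\begin{prp}\label{commute}
The compact operators $T_{\chi,\chi'}$ are self-adjoint and commute with one another.
\end{prp}
\begin{prf}
Let $u,v$ and $\rho$ be smooth, so that $\rho_*\iota u$ and $\rho_*\iota v$ are smooth. By (\ref{torus}),
$$\int_Xv\,B_\chi A_{\chi'}\FF(\rho_*\rho_*\iota u)=\langle\rho_*\iota v,\;\chi^*\chi'^*\FF\rho_*\iota u\rangle.$$
The right hand side is symmetric in $u$ and $v$, because each $t^*\FF$ is its own transpose. Let $\rho$ run through an approximate identity. Then $\rho_*\rho_*\iota u\rightarrow\iota u$ in $H^{\sigma-3}(\PP)$, so the left hand side tends to $\int_Xv\,T_{\chi,\chi'}u$. Thus $T_{\chi,\chi'}$ is symmetric, and being real it is self-adjoint.

Next consider
$$\int_XT_{\chi_1,\chi_2}u\;T_{\chi_3,\chi_4}v=\int_XB_{\chi_1}(A_{\chi_2}Ru)\;B_{\chi_3}(A_{\chi_4}Rv).$$
This is unchanged by the transpositions $(12)$ and $(34)$ of the test functions. By Propositions \ref{selfdual} and \ref{swap} it is also unchanged by $(13)$. It is therefore invariant under all permutations, and invariance under $(13)(24)$ says that the two operators commute.
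\end{prf}

\section{The spectrum}
We now have what is needed for the main result.

\begin{thm}\label{main}
Let $X$ be a smooth intersection of two quadrics of dimension $n\ge2$.

\noindent {\rm (i)} The half-densities $\psi_\lambda$, for $\lambda\in\Op_\R$, form an orthogonal basis of $L^2(X)$.

\noindent {\rm (ii)} Every linear combination of the $\Delta_i$ and $\bar\Delta_i$, defined on smooth half-densities, has a normal closure which is diagonal in this basis. The joint spectrum of $\Delta_1,\dots,\Delta_N$ is the discrete set $\Op_\R$, and each of its points has multiplicity one.

\noindent {\rm (iii)} Any smooth half-density on the very stable locus which is a joint eigenfunction of the $\Delta_i$ and $\bar\Delta_i$ is a multiple of some $\psi_\lambda$. In particular it extends continuously to $X$.
\end{thm}
\begin{prf}
(i) By Proposition \ref{commute} there is an orthonormal basis of real joint eigenvectors of the $T_{\chi,\chi'}$. Let $u$ be one of them. Then
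$$Ru(\alpha\beta x)=\Theta(\alpha,\beta)\,u(x)$$
almost everywhere, where $\Theta(\alpha,\beta)=\int_XRu(\alpha\beta x)u(x)$ is real, symmetric and locally square integrable. The points $\alpha\beta x$ cover almost all of $\PP$ and $R$ is injective, so $\Theta\ne0$.

We first show that $u$ factorizes, using symmetry as in \cite{AT}. Put $\tilde u=u\circ\pi$. The function $Ru\circ\pi=\Theta\otimes\tilde u$ on $(\Sigma^\circ)^{n+2}$ is symmetric in all its variables. Exchanging the second and third gives
\begin{equation}\label{exch}
\Theta(\alpha,\beta)\,\tilde u(\gamma,\gamma')=\Theta(\alpha,\gamma)\,\tilde u(\beta,\gamma')
\end{equation}
for almost all $\alpha,\beta,\gamma\in\Sigma^\circ$ and $\gamma'\in(\Sigma^\circ)^{n-1}$. Fixing a general $(\gamma,\gamma')$ at which $\tilde u\ne0$, we see that $\Theta$ has rank one. So $\Theta=\pm\phi\otimes\phi$ for a non-zero real $\phi\in L^2_{\rm loc}(\Sigma^\circ)$. Now (\ref{exch}) says that $\tilde u$ is proportional to $\phi$ in its first variable, and by symmetry in each variable. Hence
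\begin{equation}\label{factor}
u\circ\pi={\rm const.}\,\phi^{\otimes n},\qquad Ru\circ\pi={\rm const.}\,\phi^{\otimes(n+2)}
\end{equation}
with non-zero constants.

Next we find the equation satisfied by $\phi$. Let $L$ be the operator belonging to any one point of $\Op$. Since $Ru$ satisfies (\ref{harm}), Proposition \ref{sep} shows that the $L^{(k)}(Ru\circ\pi)$ are the values at the $a_k$ of a single polynomial of degree less than $n$. Eliminating its coefficients from the first $n+1$ of these equations gives
$$\phi(\alpha^{(n+2)})\,\det\Big(\phi(\alpha^{(k)}),\ a_k\phi(\alpha^{(k)}),\ \dots,\ a_k^{n-1}\phi(\alpha^{(k)}),\ L\phi(\alpha^{(k)})\Big)_{1\le k\le n+1}=0$$
as a distribution on the set where the $a_k$ are distinct. Choose $n+1$ Lebesgue points of $\phi$, with distinct images in $\C$, at which $\phi\ne0$. Integrate all the variables except the first against narrow bump functions of integral one centred at these points. The coefficient of $L\phi(\alpha^{(1)})$ is close to a Vandermonde determinant times a product of non-zero values of $\phi$, so it is non-zero. We obtain $L\phi=g(a)\phi$, with $g$ a polynomial of degree less than $n$, outside the preimage of $n+1$ small discs.

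The discs can be taken arbitrarily small and $\phi\ne0$ on a set of positive measure, so different choices give the same $g$. Making a second choice with disjoint discs, we conclude that $L_\lambda\phi=0$ on the whole of $\Sigma^\circ$, where $L_\lambda=L-g$ and $\lambda\in\Op$.

Since $\phi$ is real, $\bar L_\lambda\phi=0$ too. So $\phi=\sum h_{jk}f_j\bar f_k$ with $h$ locally constant. The $f_j$ are holomorphic across the finitely many points of $\Sigma\setminus\Sigma^\circ$, and so $\phi$ extends to a global solution. By Section \ref{real}, $\lambda$ is real and $u$ is a multiple of $\psi_\lambda$. Thus some of the $\psi_\lambda$ already form an orthogonal basis. As they are all non-zero and mutually orthogonal, every one of them belongs to it.

(ii) Let $A$ be such a linear combination, and let $A'$ be the normal operator which is diagonal in the basis $\psi_\lambda$ with the corresponding eigenvalues. By (\ref{transpose}) and Proposition \ref{eigen}, $A'$ extends $A$. By the same proposition the closure of $A$ is defined on the span of the $\psi_\lambda$, which is a core for $A'$. So the closure is $A'$. The statement about the spectrum follows, since bounded subsets of $\Op_\R$ are finite.

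(iii) Let the eigenvalues of a non-zero eigenfunction be $\lambda_i$ and $\bar\nu_i$. The degree bound in Proposition \ref{sep} shows that $\lambda,\nu\in\Op$, and the pull-back is annihilated by every $L^{(k)}_\lambda$ and $\bar L^{(k)}_\nu$. It is therefore a flat section of the external tensor product of $n$ copies of $V_\lambda\otimes\bar V_\nu$ over the complement of a divisor in $\Sigma^n$. A flat section extends across a divisor, and $H^0(\Sigma,V_\lambda\otimes\bar V_\nu)$ has dimension at most one by irreducibility. So the pull-back is $\phi^{\otimes n}$ for a global $\phi$ with $L_\lambda\phi=0=L_\nu\bar\phi$. If $g=L_\lambda-L_\nu$, which is a holomorphic quadratic differential, integration by parts on $\Sigma$ gives
$$0=\int_\Sigma(\phi L_\lambda\bar\phi-\bar\phi L_\lambda\phi)\,\bar g=\int_\Sigma|\phi|^2|g|^2.$$
Hence $\nu=\lambda$, this point is real, and $\phi$ is a multiple of $\phi_\lambda$.
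\end{prf}

\begin{rmks}

\noindent 1. Taking adjoints in (ii), if $u$ and the distribution $\Delta_iu$ both lie in $L^2(X)$ then $u$ is in the domain of the diagonal operator, and likewise for $\bar\Delta_i$. The Schwartz space of \cite{EFK1} therefore consists of the series $\sum u_\lambda\psi_\lambda/\Vert\psi_\lambda\Vert$ for which $|\lambda|^ku_\lambda$ is square summable for all $k$. Every formally self-adjoint polynomial in the $\Delta_i,\bar\Delta_i$ is essentially self-adjoint on this space, which is the form in which the conjecture is stated there.

\noindent 2. Part (iii) is the version proposed in \cite{Te}, where eigenfunctions are required only to be single-valued.
\end{rmks}

\section{Hecke eigenvalues}
From (\ref{factor}) we have $R\psi_\lambda=c_\lambda\psi^\PP_\lambda$ for a non-zero real number $c_\lambda$. One real oper is known in advance. The Poincar\'e metric of $\Sigma$ is $S$-invariant, so uniformization defines a point of $\Op_\R$. We denote its data by $\phi_0,\psi_0,c_0$, so that $\phi_0>0$ and $|d\zeta|/\phi_0$ is the Poincar\'e metric of curvature $-4$. Comparison with this oper allows us to dispense with the averaging in (\ref{hecke}).

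\begin{thm}\label{values}
With the normalization (\ref{norm}), $c_\lambda$ is a constant $c$ independent of $\lambda$. The formula
$$T_{\alpha,\beta}\,\psi_\lambda=c\,\phi_\lambda(\alpha)\phi_\lambda(\beta)\,\psi_\lambda,\qquad\alpha,\beta\in\hat\Sigma,$$
defines a norm-continuous family of commuting compact self-adjoint operators on $L^2(X)$, for which (\ref{hecke}) holds almost everywhere. Their norms are
$$\Vert T_{\alpha,\beta}\Vert=|c|\,\phi_0(\alpha)\phi_0(\beta).$$
\end{thm}
\begin{prf}
We compare singularities along the dual variety of $X$. Choose general $x\in\hat X$ and $\alpha\in\Sigma^\circ$, so that $\psi_\lambda(x)\ne0$ and $a,a_1,\dots,a_n$ are distinct points of $\C\setminus\{\mu_1,\dots,\mu_N\}$. The vector $y=\alpha\alpha x$ has coordinates $(a-\mu_i)x_i$, and so represents the hyperplane tangent at $x$ to the quadric $aq-q_1=0$. As $x$ and $\alpha$ vary, $y$ sweeps out the dual variety, whose tangent hyperplane at $y$ is $x$.

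We have $p_y(z)=(a-z)^2p_x(z)$. For a point near $y$, let $\zeta\pm\eta/2$ be the $\zeta$-coordinates of the two roots near $a$. Then $a_1,\dots,a_n,\zeta,\eta^2$ are holomorphic coordinates on $\PP$, in which the dual variety is $\eta^2=0$. The Taylor series of $\phi_\lambda(\zeta+\eta/2)\phi_\lambda(\zeta-\eta/2)$ contains only terms $\eta^j\bar\eta^k$ with $j+k$ even, and by (\ref{norm}) the coefficient of $\eta\bar\eta$ is $-1/2$. So near $y$
$$\psi^\PP_\lambda=f_\lambda+g_\lambda|\eta^2|,\qquad g_\lambda(y)=-\frac12\psi_\lambda(x),$$
with $f_\lambda,g_\lambda$ smooth. This is a conormal distribution, and its principal symbol over $y$ is $g_\lambda(y)$ times the non-zero symbol of $|\eta^2|$.

By (\ref{kernel}), $\FF$ is an invertible elliptic Fourier integral operator. Its canonical transformation is the Legendre transformation, which takes a covector at $x$ with kernel the hyperplane $y$ to a covector at $y$ with kernel $x$. Let $h$ be a smooth function on $\PP$ which equals $\psi_\lambda/\psi_0$ on $X$ near $x$. Then $\iota\psi_\lambda=h\,\iota\psi_0$ near $x$, and therefore
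$$R\psi_\lambda=(\FF h\FF^{-1})R\psi_0$$
microlocally near the conormal to the dual variety at $y$. By Egorov's theorem $\FF h\FF^{-1}$ is a pseudodifferential operator of order zero whose principal symbol there is $h(x)$, and such an operator multiplies the principal symbol of a conormal distribution by its own (\cite{Ho}, Sections 18.2 and 25.3). Hence $c_\lambda g_\lambda(y)=h(x)c_0g_0(y)$, which says that $c_\lambda=c_0$.

It remains to estimate $\phi_\lambda$. On a component $\Omega$ of the set $\phi_\lambda\ne0$, the metric $|d\zeta|/|\phi_\lambda|$ has curvature $-4$, and it is complete because $\phi_\lambda$ is smooth and vanishes on the boundary. It is thus the Poincar\'e metric of $\Omega$, and the Schwarz lemma gives $|\phi_\lambda|\le\phi_0$.

We claim moreover that $\sup|\phi_\lambda|/\phi_0\rightarrow0$ as $\lambda\rightarrow\infty$. If not, take a sequence $\lambda\rightarrow\infty$ and points of $\Sigma$ at which the ratio is bounded below. Let $k_\lambda$ be the universal covering map from the unit disc to the component containing the chosen point, sending $0$ to that point. The norm of $k_\lambda'(0)$ in the Poincar\'e metric of $\Sigma$ is this ratio. Since $\Sigma$ is compact and hyperbolic, a subsequence converges to a map $k$ from the disc to $\Sigma$ with $k'(0)\ne0$. The local inverses of $k_\lambda$ are projective charts for $L_\lambda$, and their Schwarzian derivatives converge near $k(0)$. So $\lambda$ is bounded along the subsequence, a contradiction.

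Compactness, norm continuity and the value of the norm now follow. Both sides of (\ref{hecke}) are continuous maps from $L^2(X)$ to $L^2_{\rm loc}(\Sigma^\circ\times\Sigma^\circ\times X)$, and they agree on each $\psi_\lambda$.
\end{prf}

\begin{rmks}

\noindent 1. The eigenvalue has the form predicted in \cite{EFK2} for a product of two Hecke operators.

\noindent 2. When $N$ is even, $\Sigma$ is an unramified covering of the hyperelliptic curve $y^2=P(a)$. The Poincar\'e metric of any hyperelliptic curve is therefore a constant multiple of
$$\frac{|da|^2}{|P(a)|\;\Vert T_{\alpha,\alpha}\Vert}.$$
For the punctured sphere, a relation of this kind between the leading Hecke eigenvalue and uniformization appears in \cite{EFK3}.
\end{rmks}

\section{Nodal curves}
The eigenfunction $\psi_\lambda$ vanishes at $x$ exactly when one of the roots of $p_x$ lies under the zero set $Z_\lambda\subset\Sigma$ of $\phi_\lambda$. As in a Sturm--Liouville problem, this set determines the eigenvalue. By a {\it multicurve} we mean a finite, possibly empty, disjoint union of homotopically non-trivial simple closed curves, with parallel components allowed. The next statement is the equivariant form of the known classification of projective structures with real monodromy \cite{Fa,Go}, which was used to provide quantum numbers in \cite{Te}.

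\begin{prp}
The map $\psi_\lambda\mapsto Z_\lambda$ induces a bijection from the basis of Theorem \ref{main} to the set of $S$-invariant isotopy classes of multicurves on $\Sigma$.
\end{prp}
\begin{prf}
By Thurston's theorem (see \cite{Du}) each projective structure on a closed surface of genus at least $2$ is obtained in a unique way by grafting a hyperbolic surface along a measured lamination. By Scannell and Wolf \cite{SW}, grafting along a fixed lamination is a homeomorphism of Teichm\"uller space. So projective structures on $\Sigma$ are in natural bijection with measured laminations, and $\Op$ corresponds to the $S$-invariant ones.

If the lamination is $\pi$ times a multicurve, the associated pleated plane in hyperbolic $3$-space is bent only through multiples of $\pi$. It lies in one totally geodesic plane, whose boundary circle is preserved by the monodromy. Hence $\lambda$ is real.

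Conversely let $\lambda$ be real. By (\ref{norm}), $Z_\lambda$ is smooth. We have seen that each component of its complement carries its Poincar\'e metric, so the monodromy of the component is faithful. If one component were a disc, its boundary would have trivial monodromy, the adjacent component would also be a disc, and $\Sigma$ would be a sphere. So $Z_\lambda$ is a multicurve, and each component of the complement consists of a convex core, possibly a single geodesic, together with funnels. In a projective chart a funnel is a sector of angle $\pi/2$ modulo a dilation. The two funnels which meet along a component of $Z_\lambda$ thus form a grafting annulus of angle $\pi$. On removing these annuli the cores fit together to give a closed hyperbolic surface, and so the lamination is $\pi Z_\lambda$.
\end{prf}

\section{The orthogonal group}
The expressions (\ref{Delta}) belong to the enveloping algebra of $O(N,\C)$, a group which acts on $Q$ but does not preserve $X$. We finish by showing that it nevertheless acts on $L^2(X)$.

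For $v$ of weight $N$ and $G$ of weight $m$ on $\hat Q$, the pairing $\int_QvG=\langle v\,\delta(q),G\rangle$ is invariant under $O(N,\C)$. The group commutes with $\FF$, so it also preserves the form
$$b(v,v')=\langle v\,\delta(q),\FF(v'\delta(q))\rangle$$
on functions of weight $N$. The map $v\mapsto v\,\delta(q)$ is the transpose of the trace $H^2(\PP)\rightarrow H^1(Q)$, and $\FF$ takes $H^{-2}(\PP)$ to $H^2(\PP)$, so $b$ is continuous on $H^{-1}(Q)$.

\begin{thm}
The formula
$$Wv=\sum_{\lambda\in\Op_\R}\left(\int_Qv\,\psi^Q_\lambda\right)\frac{\psi_\lambda}{\Vert\psi_\lambda\Vert^2}$$
defines a bounded map $H^{-1}(Q)\rightarrow L^2(X)$ with dense image, and $c\Vert Wv\Vert^2=b(v,\bar v)$. There is a unique unitary representation of $O(N,\C)$ on $L^2(X)$ for which $W$ is equivariant. On the image of the smooth functions, the element (\ref{Delta}) of the enveloping algebra acts as the closure of the operator $\Delta_i$ on $X$.
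\end{thm}
\begin{prf}
Consider the vectors $v=B_\chi^tu$, where $u\in L^2(X)$ and $B_\chi^t$ is the transpose of $B_\chi$. They span a dense subspace of $H^{-1}(Q)$, because a function in $H^1(Q)$ annihilated by every $B_\chi$ vanishes almost everywhere. For such a vector $v\,\delta(q)=\chi_*\iota u$, so the restriction of $\FF(v\,\delta(q))$ to $Q$ is $A_\chi Ru$. With $v'=B^t_{\chi'}u'$ we therefore have
$$b(v,v')=\int_Xu\,T_{\chi,\chi'}u',\qquad \int_Qv\,\psi_\lambda^Q=\left(\int\chi\phi_\lambda\,d^2a\right)\int_Xu\,\psi_\lambda.$$
By Theorems \ref{main} and \ref{values} these give $b(v,v')=c\int_XWv\,Wv'$. Since $b$ is continuous, $W$ extends to a bounded map on $H^{-1}(Q)$ satisfying the same identity. The extension is given by the stated formula because $\psi^Q_\lambda\in H^1(Q)$. Taking $u=\psi_\lambda$ and a suitable $\chi$ shows that the image contains $\psi_\lambda$.

As $b$ is invariant, $Wv\mapsto W(gv)$ is well defined and extends to a unitary operator for each $g\in O(N,\C)$. This representation is continuous because the action on $H^{-1}(Q)$ is. Finally, each $x_i\partial_j-x_j\partial_i$ is skew for the pairing on $Q$, so for smooth $v$ Proposition \ref{eigen} gives $\int_Q(\Delta_iv)\,\psi^Q_\lambda=\lambda_i\int_Qv\,\psi^Q_\lambda$. By Theorem \ref{main}(ii) this says that $W\Delta_iv=\Delta_iWv$.
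\end{prf}

\begin{rmks}

\noindent 1. Although we have not used the fact, the Bruhat decomposition of $SL(2,\C)$ identifies $b$ with the form by which Li \cite{Li} constructs the theta lift of the trivial representation. That lift is the minimal representation of $O(N,\C)$.

\noindent 2. The products $\psi_\lambda^Q$ are complex analogues of B\^ocher's cyclidic harmonics \cite{Bo}. The theorem expands the kernel (\ref{kernel}) on $Q\times Q$ as a multiple of $\sum_\lambda\psi^Q_\lambda(x)\psi^Q_\lambda(y)/\Vert\psi_\lambda\Vert^2$.
\end{rmks}

\end{document}
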